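# The critical point of the Holme–Newman model

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the model of Holme and Newman, an individual either copies the opinion of a neighbor or moves one of its ties to someone who agrees with it. They predicted a critical rewiring probability that separates many small communities from one giant community. We prove that the transition is sharp and locate it, when the mean degree $L$ is at least polylogarithmic and the number of opinions is at most a small power of $L$. The critical odds of copying to rewiring are $2/L$, whatever the initial opinion frequencies. With less copying, the frequencies freeze at their initial values. With more, they converge to a Fleming–Viot process and one opinion takes over.

## 1. Introduction

People tend to agree with their acquaintances. They adopt the views of those they know, and they seek out those who share their views. Holme and Newman [9] combined these two mechanisms in one model. From simulations they predicted a critical rewiring probability, above which the population breaks into small communities and below which a giant community forms.

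Much of the later work concerns a variant with two opinions in which only *discordant* edges, those joining different opinions, are updated. Vazquez, Eguíluz and San Miguel [13] estimated a transition point by a pair approximation. For rewiring to the same opinion, Durrett et al. [5] conjectured three things:

- The critical value does not depend on the initial frequencies.
- Below it, the density of discordant edges follows a parabola in the opinion frequency, while that frequency diffuses.
- Below it, the process ends near consensus.

There are few theorems. On dense graphs, Basu and Sly [2] proved that this variant fragments quickly when copying is rare enough and persists when it is frequent enough. They obtained neither a sharp transition nor near-consensus. Basak, Durrett and Zhang [1] extended some of their results to degrees $n^a$. Eichhorn, Hermann and Seiler [6] treat a model in which edges are deleted. Diffusion limits are known when rewiring ignores the opinions (see [4]). To our knowledge, no critical point has been identified for a voter model that rewires according to opinion.

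In this paper we find the critical point for the original rule of Holme and Newman.

**Description 1.1.** There are $n$ vertices, each with an opinion in $[0,1]$, and $nL/2$ edges. Loops and parallel edges are allowed. At each step a vertex $u$ is chosen uniformly. If it is isolated, nothing happens. Otherwise a half-edge at $u$ is chosen uniformly. Let $v$ be the vertex at its other end.

- *Rewiring.* With probability $\phi$, the end at $v$ moves to a uniformly chosen holder of the opinion of $u$, possibly $u$ itself.
- *Copying.* With probability $1-\phi$, the vertex $u$ adopts the opinion of $v$.

The initial opinions are given, and the initial endpoints of the edges are independent and uniform.

**Assumption 1.2.** We have $(\log n)^{100}\le L\le n$ and $\phi=L/(L+2\beta)$, where $\beta>0$ is fixed.

We let each step last for time $h=1/(n(L/2+\beta))$. A vertex then rewires at rate $L/2$ and copies at rate $\beta$, and a typical edge moves at rate $1$.

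Our approach comes from Gupta's analysis of cell polarity [8]. There a fast feedback pins the mass on the cell membrane at an equilibrium value. That value is positive when an associated branching process is supercritical, and the slow dynamics that remain are those of a neutral Fleming–Viot process. Here the fast variable is the density of discordant edges. Copying replenishes it and rewiring depletes it. The equilibrium is a function of two times instead of a number, but a branching process again decides whether it is positive.

Section 2 states the results. Section 3 interprets them and says what is left open. Section 4 contains the proofs.

## Notation

The number of holders of opinion $i$ is $N_i(t)$, and $p_i=N_i/n$. The fraction of edges that are discordant is $D(t)$. The *freezing time* $\zeta$ is the first time at which $D=0$. No opinion changes after $\zeta$.

Limits are taken as $n\to\infty$, and w.h.p. means with probability tending to one. Positive constants $c,C$ depend only on $\beta$ and may change from line to line. We write $\|\cdot\|$ for the Euclidean norm and the operator norm.

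## 2. The main results

We begin with the fragmented phase. It requires no condition on the opinions.

**Theorem 2.1.** *Let $\beta<1$. Then w.h.p. $\zeta\le C\log n$ and, uniformly in $i$,*
$$N_i(\zeta)=(1+o(1))N_i(0)+O(\log^3n).$$

The other phase is described by a branching process.

**Definition 2.2.** Each individual has a length $y\ge0$. It draws independent exponential variables $\xi$ and $\eta$, with rates $\beta$ and $1$. If $\xi\ge y$, it has no children. Otherwise it has two children, of lengths $|y-\xi-\eta|$ and $\eta$. Let $q(y)$ be the extinction probability starting from one individual of length $y$, and put
$$a(\beta)=1-\int_0^\infty e^{-y}q(y)^2\,dy .$$

**Proposition 2.3.** *If $\beta\le1$, then $q\equiv1$. If $\beta>1$, then $q(y)\le e^{-cy}$, so $a(\beta)>0$. Moreover $a(\beta)\to0$ as $\beta\downarrow1$.*

The neutral Fleming–Viot process with rate $\theta$ is the continuous process $\nu$ of probability measures on $[0,1]$ such that, for continuous $g$, $\langle g,\nu_t\rangle$ is a martingale with quadratic variation $\theta\int_0^t\operatorname{Var}_{\nu_s}(g)\,ds$. Its law is determined by $\theta$ and $\nu_0$ [7, Theorem 3.2].

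**Theorem 2.4.** *Let $\beta>1$, and suppose that every opinion present at time $0$ has at least $nL^{-1/100}$ holders.*

(A) *In probability,*
$$\sup_{t\ge4\log n}\Big|D(t)-a(\beta)\Big(1-\sum_ip_i(t)^2\Big)\Big|\to0 .$$

(B) *Let $\nu^n_t=\sum_ip_i(nt)\delta_i$. If $\nu^n_0$ converges weakly to $\nu_0$, then $\nu^n$ converges in distribution, in the Skorohod topology, to the neutral Fleming–Viot process with rate $2\beta a(\beta)$ started from $\nu_0$.*

(C) *W.h.p. $\zeta<\infty$, and at time $\zeta$ one opinion is held by all but at most $L^{1/10}$ vertices. This opinion is $i$ with probability $p_i(0)+o(1)$.*

Together the two theorems give the transition.

**Corollary 2.5.** *Assign $K$ opinions independently and uniformly, where $K\to\infty$ and $K\le L^{1/100}/2$. The share of the largest final community tends in probability to $0$ if $\beta<1$ and to $1$ if $\beta>1$.*

*Proof.* W.h.p. all initial shares are $(1+o(1))/K$. Apply Theorems 2.1 and 2.4(C). ∎

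## 3. The sociological interpretation

The critical point $\beta=1$ corresponds to $\phi=L/(L+2)$. One opinion takes over when individuals consult their neighbors more often than a tie is replaced. The threshold does not depend on the initial shares. The equilibrium density of disagreement vanishes continuously there, while the final share of the largest community jumps.

For two opinions, part (A) gives the parabola $2a(\beta)p(1-p)$ and part (B) gives a Wright–Fisher diffusion. The picture proposed in [5] therefore holds for the Holme–Newman rule throughout the supercritical phase.

Informally, Definition 2.2 arises as follows. Suppose we want the correlation between the opinions of one vertex at times $s<t$. The vertex last copied a neighbor at time $t-\xi$. The edge it used was created at time $t-\xi-\eta$, when the two agreed. The correlation thus factors into one for the vertex, between $s$ and $t-\xi-\eta$, and one for the neighbor, over an interval of length $\eta$. Repeating this step produces the branching process.

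The resulting equation resembles the two-time equations of spin glass dynamics [3], and solving a quadratic equation by branching goes back to McKean [10]. As in [2], we propagate a spectral gap and degree bounds together up to a stopping time. Our martingale $Z_i$ adapts the degree-weighted conservation law of the voter model on a fixed graph [11].

Several cases remain open. We do not treat bounded degree, which is the regime simulated in [9], or the point $\beta=1$. When the number of opinions is proportional to $n$, we prove only the fragmented phase, and we do not claim that the threshold is still $1$. Our proofs also use the fact that concordant edges are rewired, so they do not apply to the variant of [2, 5].

## 4. Proofs

### 4.1. Preliminary estimates

Put $\ell=L^{1/100}$, so that $\ell\ge\log n$ and $n\ge\ell^{100}$. Let $A$ be the adjacency matrix, with loops counted twice, and let $d_u$ be the degree of $u$. Write
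$$B=A/L,\qquad x_u=d_u/L,\qquad X=\operatorname{diag}(x),\qquad \Delta=X-B .$$

Let $f_i$ be the indicator vector of opinion $i$, and let $\Pi_t$ be the orthogonal projection onto the span of the $f_i(t)$. Let $J$ be the projection onto constants, and set $\Pi_t=J$ for $t<0$. Finally put
$$G_t=\int_0^\infty e^{-s}\,\Pi_{t-s}\,ds .$$

Paths are constant between steps. The *drift* of a quantity is its expected change in one step divided by $h$. The quantity minus the integral of its drift is its *martingale part*. Covariance rates are defined in the same way.

**Lemma 4.1.** *While all degrees are positive, the drifts of $B$, $f_i$ and $x_u$ are*
$$\Pi-\tfrac12(X^{-1}B+BX^{-1}),\qquad-\beta X^{-1}\Delta f_i,\qquad\frac12\sum_v\frac{B_{uv}}{x_ux_v}(x_v-x_u).\tag{4.1}$$
*Moreover*
$$Z_i=\sum_uf_i(u)\,\frac{1+2\beta x_u}{1+2\beta}$$
*is a martingale, and $\sum_iZ_i=n$.*

*Proof.* The vertex $u$ creates an edge to $w$ at rate $\frac L2\Pi_{uw}$. It removes an edge to $v$ at rate $\frac L2B_{uv}/x_u$, and it copies $v$ at rate $\beta B_{uv}/x_u$. This gives (4.1).

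Since the entries of $\Delta f_i$ sum to zero, copying contributes $-\beta\sum_u(\Delta f_i)_u/x_u$ to the drift of $(1+2\beta)Z_i$. Rewiring contributes the opposite amount. ∎

We use the matrix Freedman inequality [12, Theorem 1.2]. Let $M_k$ be a martingale of symmetric $d\times d$ matrices with $M_0=0$ and increments of norm at most $b$. Let $W_k$ be its predictable quadratic variation. Then
$$\mathbb P\big(\exists k:\|M_k\|\ge z,\ \|W_k\|\le v\big)\le2d\exp\Big(-\frac{z^2}{2v+2bz/3}\Big).$$
For $d\le n$ it follows that, outside probability $n^{-20}$,
$$\|M_k\|\le C\big(\sqrt{v\log n}+b\log n\big)\quad\text{as long as }\|W_k\|\le v.\tag{4.2}$$
There are at most $Cn^4$ steps before time $n^2$. We may therefore take union bounds over pairs of times and pairs of opinions or vertices.

Let $\tau_0$ be the minimum of $n^2$ and the first time at which $\|x-1\|_\infty>1/\ell$. Let $P_{s,t}$ be the propagator of the linear equation
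$$\dot y_u=\frac12\sum_v\frac{B_{uv}}{x_ux_v}(y_v-y_u).$$
It is doubly stochastic. Put $T=\log n$.

**Lemma 4.2.** *W.h.p. the following hold for all $0\le s\le t\le\tau_0$ and all $i,j$.*

(a) *We have $\|x_0-1\|_\infty\le C\ell^{-49}$ and $\|x_t-P_{s,t}x_s\|_\infty\le C(t-s+1)\ell^{-49}$.*

(b) *We have $\|B_t-G_t\|\le C/\ell$.*

(c) *We have $|Z_i(t)-Z_i(s)|\le C(\sqrt{N_i(s)v}+v)$, where $v=(t-s+1)\log n$.*

(d) *If $t-s\ge C\log n$, every edge is rewired during $[s,t]$.*

(e) *If $N_i(s),N_j(s)\ge\ell^6$ and $t-s\le4T$, the martingale part of*
$$r\mapsto\frac{\langle(I-J)f_i(s),f_j(r)\rangle}{\sqrt{N_i(s)N_j(s)}}$$
*changes by at most $C\ell^{-2}$ over $[s,t]$.*

*Proof.* Before $\tau_0$, each vertex takes part in rewirings at rate at most $CL$. A rewiring changes $B$ by a matrix of norm at most $4/L$ supported on three vertices. By (4.2), the martingale parts of $B$ and of each $x_u$ vary by at most $C\sqrt{\log n/L}\le C\ell^{-49}$ on intervals of length one. Applied to the independent initial edges, (4.2) gives the same bound for $\|B_0-J\|$ and $\|x_0-1\|_\infty$.

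Now use variation of constants, integrating by parts on unit intervals. This proves (a). It also proves (b), since $\|B\|\le2$ and the drift of $B$ is $\Pi-B+O(1/\ell)$.

Vertices enter or leave opinion $i$ at rate at most $CN_i$. Hence $Z_i$ has bounded jumps and variance rate at most $CN_i$, and $Z_i=(1+O(1/\ell))N_i$. Apply (4.2), stopping when $Z_i$ exceeds $2Z_i(s)+C'v$. For large $C'$ the resulting bound shows that this level is not reached, which proves (c).

Part (d) holds because each edge is rewired at rate at least $1/2$.

In (e), the jumps are at most $(N_i(s)N_j(s))^{-1/2}$. By (c) they occur at rate at most $CN_j(s)$. Thus (4.2) applies with $b=C\ell^{-6}$ and $v=C\ell^{-5}$. ∎

Let $\tau_1$ be the minimum of $\tau_0$ and the first step at which one of these estimates fails. Then $\tau_1=\tau_0$ w.h.p. One step changes $x$ and $B$ by $O(1/L)$, so the bounds on these quantities remain valid at $\tau_1$ with larger constants.

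### 4.2. Proof of Theorem 2.1

Part (a) of Lemma 4.2 shows that, for every fixed $C$, w.h.p. $\tau_1>C\log n$. Since $G_t$ is positive semidefinite, up to time $\tau_1$ we have
$$\Delta=I-B+o(1),\qquad B\succeq-o(1)I .\tag{4.3}$$
Put
$$Y=\sum_i\langle f_i,\Delta f_i\rangle=nD,\qquad U=\sum_i\|\Delta f_i\|^2,\qquad\Phi=(1+\beta)Y-\beta U .$$
By (4.3), $U\le(1+o(1))Y$. Hence $Y/2\le\Phi\le2Y$. We now bound the drift of $\Phi$.

*Rewiring.* Each discordant edge is removed at rate $1+o(1)$. The edge that replaces it is concordant and contributes nothing to any $\Delta f_i$. So rewiring contributes $-(1+o(1))Y$ to the drift of $Y$.

The terms of $(\Delta f_i)_u=\sum_vB_{uv}(f_i(u)-f_i(v))$ all have the same sign. Rewiring therefore contributes $-(1+o(1))(\Delta f_i)_u$ to the drift of this entry. By convexity it contributes at least $-(2+o(1))U$ to the drift of $U$. Its contribution to the drift of $\Phi$ is thus at most
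$$-(1+\beta)Y+2\beta U+o(Y).$$

*Copying.* Write $\Phi=\sum_i\langle f_i,Hf_i\rangle$, where $H=((1+\beta)I-\beta\Delta)\Delta$. The contribution of copying is
$$-2\beta\sum_i\langle Hf_i,X^{-1}\Delta f_i\rangle+\beta\sum_i\sum_{u,v}\frac{H_{uu}}{x_u}B_{uv}(f_i(u)-f_i(v))^2 .$$
By (4.3), $(1+\beta)I-\beta\Delta\succeq(1-o(1))I$. So the first term is at most $-2\beta U+o(Y)$.

Also $H=I-(1-\beta)B-\beta B^2+o(1)$, and $B$ has nonnegative entries. Hence $H_{uu}\le1+o(1)$, and the second term is at most $2\beta Y+o(Y)$.

Adding the two contributions, the drift of $\Phi$ is at most $-(1-\beta-o(1))Y\le-c\Phi$. Therefore $\mathbb E[\Phi_t;\,t<\tau_1]\le2ne^{-ct}$. Before freezing we have $\Phi\ge1/L$, so w.h.p. $\zeta\le C\log n$. The claim about $N_i(\zeta)$ follows from Lemma 4.2(c), because $\sqrt N\log n\le N/\log n+\log^3n$. ∎

### 4.3. Proof of Proposition 2.3

Let $V_k$ be the size of generation $k$ and $S_k$ its total length. Given the first $k$ generations, the next one is empty with probability $e^{-\beta S_k}$.

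Put
$$\psi(y)=\tfrac12y+\tfrac34(1-e^{-2y}).$$
Then $\frac12\le\psi'\le2$ and $\mathbb E\psi(\eta)=1$. The function $\gamma(y)=\mathbb E\psi(|y-\eta|)$ solves $\gamma'=\psi-\gamma$ with $\gamma(0)=1$. It follows that $\gamma=\psi+\psi'-1$.

For an individual of length $y$, let $W$ be the sum of $\psi$ over its children, minus $\psi(y)$. Then
$$\mathbb EW=\int_0^y\beta e^{-\beta(y-r)}(\gamma(r)+1)\,dr-\psi(y)=(\beta-1)\int_0^ye^{-\beta(y-r)}\psi'(r)\,dr .\tag{4.4}$$

If $\beta\le1$, the sum of $\psi$ over generation $k$ is a nonnegative supermartingale. So $\sup_kS_k<\infty$, and the process dies out almost surely.

If $\beta>1$, then (4.4) gives $\mathbb EW\ge c\min(y,1)$. We have $|W|\le2\xi+4\eta$ when $\xi<y$, and $|W|\le2y$ otherwise. Hence $\mathbb E[W^2e^{\delta|W|}]\le C\min(y,1)$ for small $\delta>0$.

Taylor's formula now gives $\mathbb Ee^{-\delta W}\le1$ for all $y$, once $\delta$ is small enough. Thus $\exp(-\delta\sum\psi)$, with the sum over generation $k$, is a supermartingale. It equals $1$ after extinction, so $q(y)\le e^{-\delta\psi(y)}\le e^{-\delta y/2}$.

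Finally, $1-q(y)$ is the decreasing limit of $\mathbb P(V_k>0)$, and each of these probabilities is continuous in $\beta$. So $1-q(y)$ is upper semicontinuous in $\beta$, and it vanishes at $\beta=1$. Dominated convergence gives the last claim. ∎

### 4.4. Proof of Theorem 2.4

There are at most $\ell$ opinions. Call an opinion *live* until it first has fewer than $\ell^6$ holders, and *dead* from then on. Once an opinion has no discordant edge, its set of holders never changes again.

Fix a time $t$. For $0\le s\le t$, let $E_s$ be the matrix with columns $f_i(s)/\sqrt{N_i(s)}$, where $i$ runs over the opinions live at time $t$. Put $\bar E_s=(I-J)E_s$, with $\bar E_s=0$ for $s<0$. Define
$$R(s,s')=\bar E_s^{\mathsf T}\bar E_{s'},\qquad Q=I-\pi\pi^{\mathsf T},\qquad\pi_i=\sqrt{p_i(t)} .$$
Both $R(s,s')$ and $Q$ have norm at most one. Increasing $t$ replaces $R(s,s')$ by a principal submatrix.

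Choose $c_0>0$ such that $q\le1-3c_0$ on $[1,2]$. Let $\tau$ be the minimum of $\tau_1$ and the first time $t$ at which one of the following occurs.

1. We have $\|R(s,t)\|>1-c_0$ for some $s\in[t-2,t-1]$.
2. A dead opinion has more than $\ell^8$ holders, or has a discordant edge more than $\ell^{18}$ time units after its death.
3. Two live opinions each have at most $\ell^{22}$ holders.

Below, $o(1)$ denotes a matrix or number whose norm is bounded by a deterministic sequence tending to zero, uniformly in $t<\tau$. Note that $\|\pi\|=1-o(1)$, so $Q^2=Q+o(1)$.

**Lemma 4.3.** *For $t<\tau$ and $\max(0,t-3T)\le s\le s'\le t$,*
$$R(s,s')=e^{-\beta(s'-s)}Q+\int_s^{s'}\beta e^{-\beta(s'-r)}\int_{t-4T}^re^{-(r-r')}R(s,r')R(r',r)\,dr'\,dr+o(1).\tag{4.5}$$

*Proof.* By Lemma 4.2(c), the sizes of the live opinions change by factors $1+o(1)$ on the nonnegative part of the window $[t-4T,t]$. In particular $R(s,s)=Q+o(1)$.

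We first show that, for $r'$ in the window and $r\in[s,t]$,
$$\bar E_s^{\mathsf T}\Pi_{r'}E_r=R(s,r')R(r',r)+o(1).\tag{4.6}$$
For $r'<0$ both sides vanish. For $r'\ge0$, write $\Pi_{r'}=E_{r'}E_{r'}^{\mathsf T}+FF^{\mathsf T}$. Here $F$ contains the normalized indicators at time $r'$ of the nonempty opinions that are dead at time $t$. Since $\Pi_{r'}J=J$, we may replace $E_r$ by $\bar E_r$ in (4.6). It then suffices to prove that $\bar E_s^{\mathsf T}F=o(1)$.

By condition 2 and Lemma 4.2(c), these opinions have at most $C\ell^9$ holders in total. Thus $JF=o(1)$. If none of them has a discordant edge during the window, then $E_s^{\mathsf T}F=0$.

Otherwise one of them died in $[t-4T-\ell^{18},t]$. By condition 3, just before that death all other live opinions had more than $\ell^{22}$ holders. By Lemma 4.2(c) they have at least $\ell^{21}$ holders throughout the window. Let $n_{ij}$ count the vertices with live opinion $i$ at time $s$ and dead opinion $j$ at time $r'$. Then
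$$\|E_s^{\mathsf T}F\|^2\le\sum_{i,j}\frac{n_{ij}^2}{N_i(s)N_j(r')}\le\sum_{i,j}\frac{n_{ij}}{N_i(s)}\le C\ell^{-12}.$$
This proves (4.6).

Now let $M(r)$ be the matrix whose entries are the quantities in Lemma 4.2(e). Then $M(r)=R(s,r)+o(1)$. Its martingale part has norm at most $\ell\cdot C\ell^{-2}$. By (4.1) and Lemma 4.2(b), its drift is
$$\beta\big(\bar E_s^{\mathsf T}G_rE_r-M(r)\big)+o(1).$$
The part of $G_r$ coming from times before $t-4T$ has norm at most $e^{-T}$. Variation of constants and (4.6) give (4.5). ∎

**Lemma 4.4.** *For $t<\tau$ and $t-T\le s\le t$,*
$$\|R(s,t)\|\le q(t-s)+o(1).$$
*If also $t\ge4T$, then $R(s,t)=q(t-s)Q+o(1)$.*

*Proof.* We first prove that, for some $c>0$,
$$\|R(s,s')\|\le e^{-c(s'-s)}+o(1),\qquad t-2T\le s\le s'\le t.\tag{4.7}$$
Let $\omega=1-c_0\mathbf 1_{[1,2]}$ and $\kappa=\mathbb E\omega(\eta)<1$. By condition 1, $\|R(r',r)\|\le\omega(r-r')$.

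Choose $c<\min(1,\beta)$ so small that $\mathbb E[e^{c\eta}\omega(\eta)]\le1-c/\beta$. Since $e^{-c|y-\xi-\eta|}\le e^{-cy}e^{c\xi}e^{c\eta}$, we get
$$e^{-\beta y}+\mathbb E\big[e^{-c|y-\xi-\eta|}\omega(\eta);\,\xi<y\big]\le e^{-cy}.\tag{4.8}$$

Fix $k$. Let $\delta_j$ be the supremum of $(\|R(s,s')\|-e^{-c(s'-s)})^+$ over $s\le s'$ in $[t-3T+jT/k,\,t]$. In (4.5), the times $r'<s-T/k$ have total weight $o(1)$. So (4.5) and (4.8) give $\delta_{j+1}\le\kappa\delta_j+o(1)$. Hence $\delta_k\le\kappa^k+o(1)$, and (4.7) follows because $k$ is arbitrary. We decrease $c$ if necessary so that also $q(y)\le e^{-cy}$.

Next, read (4.5) as an expectation, with $r=s'-\xi$ and $r'=r-\eta$. An interval is replaced by $Q$ when $\xi$ exceeds its length. Otherwise it is replaced by a product of two factors, whose intervals have the lengths given in Definition 2.2. If $r'<s$, we use $R(s,r')=R(r',s)^{\mathsf T}$.

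Iterate this $k$ times, using independent variables for different factors. For fixed $k$, all the times involved stay in $[t-2T,t]$ with probability $1-o(1)$. So, up to $o(1)$, $R(s,t)$ is the expectation of a product. Its factors are copies of $Q$ and one matrix $R$ for each individual of generation $k$ of the branching process started from $y=t-s$. A factor involving a negative time is zero, and such factors do not occur when $t\ge4T$.

On $\{V_k=0\}$, a product without zero factors equals $Q+o(1)$. On $\{V_k>0\}$, (4.7) bounds its norm by $e^{-cS_k}+o(1)$. Put $\varepsilon_k=\mathbb E[e^{-cS_k};V_k>0]$. The branching property gives
$$0\le q(y)-\mathbb P(V_k=0)\le\varepsilon_k .$$
Both assertions of the lemma therefore hold with error $2\varepsilon_k+o(1)$.

Finally, $\mathbb E[e^{-\beta S_k};V_k>0]$ is the probability that generation $k+1$ is the first empty one. These probabilities sum to at most one. Given $k_0$, for each $y$ one of them with $1\le k\le k_0$ is therefore at most $1/k_0$. For that $k$, Jensen's inequality gives $\varepsilon_k\le k_0^{-c/\beta}$. Let $n\to\infty$ and then $k_0\to\infty$. ∎

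We can now compute the covariances of the martingales $Z_i$. Let $4T\le t<\tau$. By (4.6) and Lemma 4.4, for $0\le y\le T$,
$$E_t^{\mathsf T}\Pi_{t-y}E_t=\pi\pi^{\mathsf T}+q(y)^2Q+o(1).$$
Since $\Delta_t=I-G_t+o(1)$, integration against $e^{-y}\,dy$ yields
$$E_t^{\mathsf T}\Delta_tE_t=a(\beta)Q+o(1).\tag{4.9}$$

For a function $g$ of the opinion, write $\bar g=\sum_ig(i)f_i$. When $u$ copies $v$, the martingale $\sum_ig(i)Z_i$ changes by $(1+O(1/\ell))(\bar g_v-\bar g_u)$. When $u$ rewires an edge to $v$, it changes by $O(|\bar g_v-\bar g_u|/L)$. The covariance rate of the martingales associated with $g$ and $g'$ is therefore
$$2\beta\langle\bar g,\Delta\bar g'\rangle+O\big(\|\bar g\|\|\bar g'\|/\ell\big).\tag{4.10}$$
Put $\theta=2\beta a(\beta)$. By (4.9) and (4.10), for live $i$ and $j$ the covariance rate of $Z_i$ and $Z_j$ is
$$\theta\big(Z_i\delta_{ij}-Z_iZ_j/n\big)+o\big(\sqrt{Z_iZ_j}\big).\tag{4.11}$$

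**Lemma 4.5.** *W.h.p. $\tau=n^2$.*

*Proof.* We rule out each possible cause of earlier stopping.

*Condition 1.* Before $\tau$, Lemma 4.4 bounds the relevant norms by $1-2c_0$. Moving either time by one step changes $R$ by $O(\ell^{-3})$. So condition 1 cannot cause the stop.

*Condition 2.* When opinion $i$ dies, $Z_i\le2\ell^6$. By the maximal inequality, $Z_i$ later reaches $\ell^8/2$ with probability at most $C\ell^{-2}$. Up to that moment or $\tau$, its expected quadratic variation is at most $C\ell^{14}$.

Each vertex entering or leaving the opinion changes $Z_i$ by at least $1/(1+2\beta)$. So, outside probability $C\ell^{-2}$, there are at most $\ell^{16}$ such changes after the death. By Lemma 4.2(d), a period of length $C\log n$ without a change leaves the opinion with no discordant edge. This happens within time $C\ell^{17}<\ell^{18}$ of the death. A union bound over the $\ell$ opinions completes this case.

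*Condition 3.* Let $\mathcal F(y,z)=\sqrt{yz}\,(y+z)^{-3/2}$. Direct differentiation gives
$$y\mathcal F_{yy}+z\mathcal F_{zz}=\mathcal F\Big(\frac3{4(y+z)}-\frac1{4y}-\frac1{4z}\Big)\le-\frac{\mathcal F}{16}\Big(\frac1y+\frac1z\Big).$$
By homogeneity,
$$y^2\mathcal F_{yy}+2yz\mathcal F_{yz}+z^2\mathcal F_{zz}=\tfrac34\mathcal F\ge0 .$$

A derivative of order $(j,k)$, with $j+k\le3$, is at most $C\mathcal Fy^{-j}z^{-k}$ in absolute value. So the error in (4.11) and the third-order Taylor terms contribute $o(1)\mathcal F(1/y+1/z)$ to the drift. It follows that $\mathcal F(Z_i,Z_j)$ is a supermartingale from time $4T$ until $\tau$ or the death of $i$ or $j$.

By Lemma 4.2(c), all opinions have at least $n/(2\ell)$ holders up to time $4T$. The supermartingale therefore starts below $C\sqrt{\ell/n}$. If condition 3 occurs for the pair $i,j$, its value is at least $c\ell^{-19}$. Summing over pairs, the probability of this is at most $C\ell^{22}n^{-1/2}\to0$.

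*The degrees.* Call *busy* the interval $[0,2]$ and the intervals of length $\ell^{18}+2$ that begin at a death. Their total length is at most $C\ell^{19}$. By Lemma 4.2(a), they increase $\|x-1\|_\infty$ by at most $C\ell^{-30}$ altogether.

The remaining times form at most $\ell+1$ intervals. On each of them the vertices split into fixed blocks with no edges between them. One block is the union of the live opinions, and each dead opinion is a block. The mean of $x$ on each block is constant during such an interval.

Let $t$ be one of these times, and let $g$ be a vector supported on one block with sum zero. For a dead block, $\Pi_sg=0$ for all $s\in[t-2,t]$. For the live block and $s\in[t-1,t]$, condition 1 gives
$$\langle g,(\Pi_s+\Pi_{s-1})g\rangle\le\big(1+\|R(s-1,s)\|\big)\|g\|^2\le(2-c_0)\|g\|^2 .$$
In both cases $\langle g,(I-G_t)g\rangle\ge e^{-2}c_0\|g\|^2$. By Lemma 4.2(b), $\Delta_t$ has a spectral gap of at least $c$ on every block.

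Consequently, in time $C\log n$ the propagator $P$ brings $x$ within $1/n$ of its block means. Apply Lemma 4.2(a) over the last $C\log n$ time units, or from the start of the interval if that is later. It shows that each of these intervals, however long, increases $\|x-1\|_\infty$ by at most $C\ell^{-48}$.

Thus $\|x-1\|_\infty\le C\ell^{-30}$ before $\tau$, and the threshold $1/\ell$ is not reached. Together with Lemma 4.2, this proves the claim. ∎

*Proof of part* (C). Consider the entropy $\mathcal H=\sum_iZ_i\log(n/Z_i)$, which lies in $[0,n\log\ell]$. By concavity, each term has nonpositive drift.

Suppose that $4T\le t<\tau$ and that two opinions are live. One of them has at most $n/2$ holders, and by (4.11) its variance rate is at least $\theta Z_i/3$. So the drift of $\mathcal H$ is at most $-c$. The expected time until $\tau$, or until only one opinion is live, is therefore at most $4T+Cn\log\ell$.

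By Lemma 4.5, w.h.p. only one opinion is live at time $n^2/2$. By condition 2, the process freezes within a further time $\ell^{18}+1$. The other opinions then have at most $\ell^9\le L^{1/10}$ holders in total. Optional stopping of the bounded martingale $Z_i/n$ identifies the probability that $i$ wins.

*Proof of part* (A). We have $nD=\sum_i\langle f_i,\Delta f_i\rangle$. Before $\tau$, the dead opinions contribute $O(\ell^9)=o(n)$. By (4.9), a live opinion contributes $N_i\big(a(\beta)(1-p_i)+o(1)\big)$. This proves the claim up to time $n^2$. By part (C), w.h.p. nothing changes after that time.

*Proof of part* (B). Let $\tilde\nu^n_t=n^{-1}\sum_iZ_i(nt\wedge\tau)\delta_i$. By Lemma 4.5, w.h.p. it is within total variation distance $1/\ell$ of $\nu^n_t$ on bounded time intervals.

For continuous $g$, the process $\langle g,\tilde\nu^n_t\rangle$ is a bounded martingale with jumps $O(1/n)$ and bounded variance rate. The dead opinions contribute $o(n)$ to $\|\bar g\|^2$. So (4.9) and (4.10) show that its predictable quadratic variation is
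$$\theta\int_0^{t\wedge(\tau/n)}\operatorname{Var}_{\tilde\nu^n_s}(g)\,ds+o(1).$$
Here the initial period of length $4T$ contributes only $O(T/n)$.

Since $[0,1]$ is compact, the sequence $\tilde\nu^n$ is tight. Every limit point is continuous and solves the Fleming–Viot martingale problem with rate $\theta$ and initial value $\nu_0$. Uniqueness for that problem completes the proof. ∎
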